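# The affine Hecke category over ℤ, and Harish-Chandra bimodules in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic $p$ larger than the Coxeter number, Losev and Bezrukavnikov–Riche identified the homotopy category of completed affine Soergel bimodules with two derived categories: equivariant coherent sheaves on the completed Steinberg variety, and a regular block of Harish-Chandra bimodules. We prove the first equivalence in every characteristic, together with a graded, uncompleted version over $\mathbb Z$. We prove the second for every very good $p$ and every pair of integral central characters, regular or singular.

## 1. Introduction

### Notation

Let $k$ be a principal ideal domain and $G$ a split, simply connected, semisimple group over $k$. Let $B=TN$ be the Borel subgroup with negative roots, and $N^+$ the opposite unipotent group. Write $\Lambda$ for the weight lattice, $W$ for the Weyl group, and $W_e=\Lambda\rtimes W$. The dominant fundamental alcove $\mathfrak a$ determines the finite and affine simple reflections $S\subset S_a$ and the group $\Omega$ of elements of length zero. Put
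$$V=(\mathfrak g/\mathfrak n)^*,\qquad \tilde{\mathfrak g}=G\times^BV,\qquad \mathrm{St}=\tilde{\mathfrak g}\times_{\mathfrak g^*}\tilde{\mathfrak g}.$$
The group $\mathbb G_m$ acts so that linear functions on $\mathfrak g^*$ have degree 2. Let $R=\operatorname{Sym}\mathfrak t$ and $Q=\operatorname{Frac}R$, with $W_e$ acting through $W$. Let $h_\alpha\in\mathfrak t$ be the coroots.

Following Abe [A1], let $\mathcal A$ be the monoidal category of graded $R$-bimodules $M$, free of finite rank on the left, equipped with a *generic decomposition*
$$Q\otimes_RM=\bigoplus_{x\in W_e}M^x,\qquad mr=x(r)m\quad(m\in M^x).$$
Morphisms preserve the decomposition. Let $R_x$ be the rank one object concentrated at $x$. For a reflection $r=t_{n\alpha}s_\alpha$ put
$$\mathsf B_r=R[c]/\big(c(c-h_\alpha)\big)\,(1),\qquad m\cdot h=(h-\langle\alpha,h\rangle c)\,m\quad(h\in\mathfrak t),$$
with the branches $c=0$ and $c=h_\alpha$ labelled by $1$ and $r$. If $\alpha:\mathfrak t\to k$ is surjective, this is the usual $R\otimes_{R^r}R(1)$. Surjectivity fails only for long roots in type $C_n$, $n\ge1$, when $2\notin k^\times$.

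Let $\mathrm{SBim}\subset\mathcal A$ be generated by the $\mathsf B_s$ ($s\in S_a$) and $R_\omega$ ($\omega\in\Omega$) under tensor products, sums, summands and grading shifts.

Suppose $k$ is a field. Let $\hat R$ be the completion of $R$ at $0$, and let $\mathrm{St}^\wedge=\mathrm{St}\times_{\mathfrak t^*}\operatorname{Spec}\hat R$. Tensoring the graded Hom modules of $\mathrm{SBim}$ with $\hat R$ and taking the Karoubi envelope gives the category $\mathrm{SBim}^\wedge$ of [L].

### Previous results

In characteristic zero, the coherent realization of the affine Hecke category is due to Bezrukavnikov [B]. Over an algebraically closed field of characteristic $p>h$, where $h$ is the Coxeter number, Losev [L, Theorems 1.2–1.4], building on [BR2], proved
$$\mathrm{SBim}^\wedge\cong\text{HC-tilt},\qquad K^b(\mathrm{SBim}^\wedge)\cong D^b(\mathrm{HC})\cong D^b\mathrm{Coh}^{G^{(1)}}(\mathrm{St}^{\wedge(1)}).\tag{1.1}$$
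Here the Harish-Chandra bimodules are completed at the trivial central character.

Bezrukavnikov and Riche [BR3] independently obtained such equivalences, as well as a constructible realization, under essentially the same bound. They explain in [BR3, §1.4] that localization theory forces this bound, and that greater generality would most likely require a direct study of the coherent category.

There are related results for the antispherical module, in characteristic zero [D] and in good characteristic [MR]. See also [BF, R] for the spherical category and [Q] for quantum groups. I know of no earlier proof of either theorem below.

### New results

**Theorem A.** *For every principal ideal domain $k$, in particular for $\mathbb Z$ and for every field, there is a monoidal triangulated equivalence*
$$K^b(\mathrm{SBim})\cong D^b\mathrm{Coh}^{G\times\mathbb G_m}(\mathrm{St}).$$
*For every field $k$ there is also a monoidal triangulated equivalence*
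$$K^b(\mathrm{SBim}^\wedge)\cong D^b\mathrm{Coh}^G(\mathrm{St}^\wedge).$$

Now let $k=\mathbb F$ be algebraically closed of very good characteristic $p$, and let $U=U(\mathfrak g)$. Identify $\operatorname{Spec}U^G$ with $\mathfrak t^*/W$ so that the trivial central character is $W\rho$.

For $a\in\Lambda\cap p\bar{\mathfrak a}$, let $U^a$ be the base change of $U$ to the completion of $U^G$ at $W(-a)$. Every integral central character occurs in this way. Let $I(a)\subset S_a$ index the walls of $p\mathfrak a$ containing $a$.

A $G$-equivariant right $U^b$-module has a canonical left $U$-action, and the category of finitely generated such modules splits according to the left central character [L, §3.2]. Let $\mathrm{HC}(a,b)$ be the summand consisting of $(U^a,U^b)$-bimodules. Let $\text{HC-tilt}(a,b)$ consist of its objects that are summands of $E\otimes U^b$ for a tilting $G$-module $E$.

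For $I,J\subset S_a$ generating finite groups $W_I,W_J$, restrict the objects $M$ of $\mathrm{SBim}^\wedge$ to bimodules over the invariant rings $(\hat R^I,\hat R^J)$. As morphisms, take the bimodule maps whose extensions to
$$(\hat R\otimes_{\hat R^I}\hat R)\otimes_{\hat R}M\otimes_{\hat R}(\hat R\otimes_{\hat R^J}\hat R)$$
preserve generic decompositions. Here the outer factors are decomposed according to $W_I$ and $W_J$. The Karoubi envelope is the category $\mathrm{SBim}^\wedge_{I,J}$ of singular Soergel bimodules; compare [A3].

**Theorem B.** *For every very good $p$ and all $a,b\in\Lambda\cap p\bar{\mathfrak a}$, there are equivalences, compatible with tensor products of bimodules,*
$$\text{HC-tilt}(a,b)\cong\mathrm{SBim}^\wedge_{I(a),I(b)},\qquad D^b\,\mathrm{HC}(a,b)\cong K^b\big(\mathrm{SBim}^\wedge_{I(a),I(b)}\big).$$

For $p>h$ and $a=b=\rho$, these theorems give equivalences between the categories in (1.1). The non-simply-connected groups allowed in [L] are obtained by taking the summands on which a central subgroup acts trivially. In type $E_8$, for example, (1.1) requires $p\ge31$, Theorem B requires $p\ge7$, and Theorem A has no restriction.

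### Method and credits

The main new step is a bound on torus weights (§4), which replaces localization theory. It is inspired by window categories [HL] and by the weight conditions defining stable envelopes.

The rank one kernels are those of [BR1]. The passage from orthogonality to Soergel bimodules follows the pattern of [BY]. For Theorem B we quantize Theorem A with the help of [BF], and then decompose into blocks as in [LY]. The last step adapts an argument from [L, §5.4].

## 2. Convolution and rank one

Put $\mathcal C=D^b\mathrm{Coh}^{G\times\mathbb G_m}(\mathrm{St})$. Fixing the first flag identifies $\mathrm{St}/G$ with $X/B$, where
$$X=\{(\xi,gB)\in V\times G/B:\ \xi|_{g\mathfrak n}=0\}.$$
The part of $X$ over the Bruhat cell of $w$ is
$$X_w=B\times^{B_w}V_w,\qquad B_w=B\cap wBw^{-1},\qquad V_w=V\cap wV.$$
Each $X_w$ has relative dimension $\operatorname{rk}V$ over $k$. So the equations of $X$ form a regular sequence, and $\mathrm{St}$ is also the derived fibre product.

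Functors and fibre products of schemes are derived. We use the usual convolution monoidal structure on the stable $\infty$-category $\mathcal C$, and write it by juxtaposition. It preserves $D^b\mathrm{Coh}$ because $\tilde{\mathfrak g}$ is smooth over $k$ and proper over $\mathfrak g^*$. We write $\approx$ for isomorphism up to grading shift, and put
$$\operatorname{Ext}^i(F,F')=\bigoplus_m\operatorname{Hom}(F,F'(m)[i]).$$

Let $\mathcal O(\lambda)$ be the line bundle on $G/B$ whose fibre at $wB$ has weight $w\lambda$. Let $\theta_\lambda$ be this bundle on the diagonal of $\mathrm{St}$, so that $\mathbf 1=\theta_0$. On $X$, left convolution with $\theta_\lambda$ is the twist by the character $k_\lambda$, and right convolution is the twist by $\mathcal O(\lambda)$.

Let $s=s_\alpha\in S$, with minimal parabolic subgroup $P$, and consider
$$\pi:\tilde{\mathfrak g}\to\tilde{\mathfrak g}_s=G\times^P(\mathfrak g/\mathfrak n_P)^*.$$
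The source is the zero divisor of a section of $\mathcal O(\alpha)$ on a $\mathbb P^1$-bundle over the target. That bundle has relative canonical sheaf $\mathcal O(-\alpha)$, so $\pi^!\approx\pi^*$.

Put $Y_s=\tilde{\mathfrak g}\times_{\tilde{\mathfrak g}_s}\tilde{\mathfrak g}$. Right convolution with $\mathcal O_{Y_s}$ is $\pi^*\pi_*$ in the second factor, and the map $\mathcal O_{Y_s}\to\mathbf 1$ induces the counit.

With the first flag fixed, $Y_s\subset V\times P/B$ has equation $\xi(\operatorname{Ad}(g)e_{-\alpha})=0$. Use coordinates $[u:v]$ on $P/B=\mathbb P^1$, with base point $u=0$. A calculation in $SL_2$ turns the equation into
$$u\,(v h_\alpha-u e_\alpha)=0.\tag{2.1}$$
Here $h_\alpha,e_\alpha$ are part of a linear coordinate system on $V$, because $G$ is simply connected. Thus $Y_s$ is the sum of the diagonal $D=\{u=0\}$ and the divisor $Z_s=\{vh_\alpha=ue_\alpha\}$. Define
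$$\mathcal B_s=\mathcal O_{Y_s}(1),\qquad\nabla_s=\mathcal O_{Z_s},\qquad\Delta_s=\mathcal O_{Z_s}(-D).$$
The divisor $D\cap Z_s\subset D$ is cut out by the invariant function $h_\alpha$. Up to grading shifts, we therefore have exact triangles
$$\mathbf 1\to\mathcal B_s\to\nabla_s,\qquad\Delta_s\to\mathcal B_s\to\mathbf 1.\tag{2.2}$$

**Lemma 2.1.**

1. *If $\langle\lambda,\alpha^\vee\rangle=0$, then $\theta_\lambda\nabla_s\approx\nabla_s\theta_\lambda$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $\Delta_s\approx\theta_{s\lambda}\nabla_s\theta_{-\lambda}$.*
2. *$\nabla_s$ is invertible, with inverse $\approx\Delta_s$.*
3. *$\mathcal B_s$ is dualizable, with both duals $\approx\mathcal B_s$.*

*Proof.* (1) On $P/B$ we have $\mathcal O(\lambda)\cong\mathcal O\otimes k_\lambda$ in the first case, and $\mathcal O(-D)\cong\mathcal O(-\lambda)\otimes k_{s\lambda}$ in the second. To see this, compare degrees and weights at the base point.

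(2) The divisor $Z_s$ has degree one on the fibres of $V\times\mathbb P^1\to V$. Hence $\mathcal O_{Z_s}$ has direct image $\mathcal O_V$. So the counit $\pi^*\pi_*\mathcal O_{Z_s}\to\mathcal O_{Z_s}$ is the restriction $\mathcal O_{Y_s}\to\mathcal O_{Z_s}$. By (2.2), $\nabla_s\Delta_s\approx\mathbf 1$. Thus $\Delta_s$ has a left inverse, and by (1) so does $\nabla_s$.

(3) An extension of invertible objects is dualizable. Its duals are the values on $\mathbf 1$ of the adjoints of right convolution with it. Both adjoints of $\pi^*\pi_*$ are $\approx\pi^*\pi_*$. ∎

## 3. A Soergel functor in all characteristics

Let $\psi\in(\mathfrak n^+)^*$ equal $1$ on the simple root vectors and $0$ on the other root vectors. Put
$$\Sigma=\{\xi\in\mathfrak g^*:\xi|_{\mathfrak n^+}=\psi\},\qquad V_\psi=V\cap\Sigma\cong\mathfrak t^*.$$
We twist the $\mathbb G_m$-action by the cocharacter $\pm2\rho^\vee$ so that it fixes $\psi$.

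If $w\ne1$, then $w\mathfrak n$ contains a simple positive root space. So $\tilde{\mathfrak g}\times_{\mathfrak g^*}\Sigma$ lies over the open cell $N^+B/B$. Over that cell the fibre product is transversal and equals $N^+\times V_\psi$. Hence the base change of $\tilde{\mathfrak g}/G\to\mathfrak g^*/G$ to the stack $\Sigma/N^+$ is $\mathfrak t^*$.

Pull back to $\mathfrak t^*\times_{\Sigma/N^+}\mathfrak t^*$ and push forward to $\mathfrak t^*\times\mathfrak t^*$. Both steps are monoidal, by base change and the projection formula. We obtain a monoidal functor to the derived category of graded $R$-bimodules:
$$\mathbb V(F)=R\Gamma(X,F)\otimes^L_{\mathcal O(V)}\mathcal O(V_\psi).$$

Let $\xi_0$ be the generic point of $\mathfrak t^*\subset V$. All the $h_\alpha$ are invertible in $Q$. So $N$ acts simply transitively on the fibre of $V\to\mathfrak t^*$ through $\xi_0$, and the fibre of $X$ over $\xi_0$ is the reduced scheme $\{wB:w\in W\}$. Consequently
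$$(X/B)\times_{\mathfrak t^*}\operatorname{Spec}Q=\coprod_{w\in W}\operatorname{Spec}Q/T.$$
Give degree $t_\lambda w$ to the weight $\lambda$ part on the component $w$. Convolution multiplies these degrees in $W_e$, and the right $R$-action on the component $w$ is the left action twisted by $w$. This gives $\mathbb V(F)$ a functorial generic decomposition, compatible with convolution.

Thus $\mathbb V$ is a monoidal functor to $\mathcal A$ on those $F$ for which $\mathbb V(F)$ is a finite free left module in cohomological degree $0$. These objects are closed under convolution, extensions and summands.

On $V_\psi$ we have $e_\alpha=1$, so (2.1) becomes $c(h_\alpha-c)=0$ with $c=u/v$. The right action of $h\in\mathfrak t$ is multiplication by
$$\xi\big(\operatorname{Ad}(u_\alpha(c))h\big)=h-\langle\alpha,h\rangle c,$$
where $u_\alpha$ is the root subgroup. Therefore
$$\mathbb V\mathcal B_s=\mathsf B_s,\qquad\mathbb V\nabla_s\approx R_s\approx\mathbb V\Delta_s,\qquad\mathbb V\theta_\lambda\approx R_{t_\lambda}.\tag{3.1}$$

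## 4. The weight bound

Order $\Lambda$ by a real linear form that is injective on $\Lambda$ and positive on the positive roots. Nonzero dominant weights are then positive. For a complex $H$ of $T$-modules with finitely generated total cohomology, let $\operatorname{top}H$ be the largest weight of its cohomology, or $-\infty$ if there is none.

Given $F\in\mathcal C$, push it forward to $V\times G/B$ and restrict to $\{0\}\times G/B$. Call the resulting perfect complex $F^0$. Put
$$\bar F=F^0\otimes\mathcal O(\rho)\otimes k_{-\rho},\qquad a_w(F)=\operatorname{top}\big(\bar F|_{wB}\big).$$
For example, $\mathbf 1^0$ is the structure sheaf of the base point. So $a_w(\mathbf 1)=-\infty$ for $w\ne1$. Its fibre at the base point is $\bigwedge^\bullet(\mathfrak n^+)^*$, which has weights $\le0$ and weight zero part $k$.

**Lemma 4.1.** *Let $s=s_\alpha\in S$, let $w<ws$ in $W$, and put $m=\max(a_w(F),a_{ws}(F))$. Then*
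$$a_w(F\Delta_s)\le m,\qquad a_{ws}(F\Delta_s)\le m.$$
*If $m\le0$, then $a_w(F\Delta_s)=0$ if and only if $a_{ws}(F)=0$.*

*Proof.* Let $C=wP/B\cong\mathbb P^1$, and write $[y]$ for its point $yB$, where $y\in\{w,ws\}$. Equivariantly for $T$,
$$\mathcal O_C(-[y])\cong\mathcal O(-\rho)\otimes k_{ys\rho}.\tag{4.1}$$
Put
$$H_y=R\Gamma(C,\bar F(-[y])),\qquad H=R\Gamma(C,\bar F(-[w]-[ws])).$$
By (4.1), $H_w\cong H_{ws}\otimes k_{-\beta}$, where $\beta=w\alpha>0$.

The two triangles $H_y\to R\Gamma(C,\bar F)\to\bar F|_{yB}$ show that $H_w$ and $H_{ws}$ agree in all weights $>m$. If $\operatorname{top}H_{ws}>m$, they would have the same top weight, contradicting $\beta\ne0$. Hence
$$\operatorname{top}H_{ws}\le m,\qquad\operatorname{top}H_w\le m-\beta.$$
The triangle $H\to H_w\to\bar F|_{wsB}$ now gives $\operatorname{top}H\le m$. It also gives $H\cong\bar F|_{wsB}[-1]$ in weights $>m-\beta$.

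On the $\mathbb P^1$-bundle $\tilde{\mathfrak g}\times_{G/P}G/B$, the kernel $\Delta_s$ has the resolution $\mathcal O(-Y_s)\to\mathcal O(-D)$. Up to grading shift, its first term is $\mathcal O(-\alpha)$ on the last flag. By base change, $(F\Delta_s)^0|_{yB}$ is the cone of a map
$$R\Gamma(C,F^0)\otimes k_{-y\alpha}\to R\Gamma(C,F^0(-[y])).$$
Twisting by $k_{y\rho-\rho}$ and using (4.1), we obtain a triangle
$$H_y\to H\to\overline{F\Delta_s}\,|_{yB}.$$
Both inequalities follow. If $m\le0$, take $y=w$ and the weight zero part. Then $\overline{F\Delta_s}|_{wB}$ and $\bar F|_{wsB}[-1]$ agree in weight zero. ∎

**Lemma 4.2.** *Suppose $a_1(F)\le0$.*

1. *$\operatorname{Ext}^*(F,\theta_\lambda)=0$ for all $\lambda>0$.*
2. *The graded complex $R\operatorname{Hom}(F,\mathbf 1)$ is perfect over $R$. Its derived reduction to $k$ is dual to the weight zero part of $F^0|_B$.*

*Proof.* **Step 1.** Let $A'=\mathcal O(V\times N^+)$, and let $A$ be its quotient defining the part of $X$ over the open cell. The defining regular sequence spans a copy of the $T$-module $\mathfrak n$ and vanishes at $(0,1)$. Let $\Phi=F\otimes^L_Ak$ be the fibre at this point, a bounded above complex. Then
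$$F^0|_B=F\otimes^L_A(A\otimes^L_{A'}k)$$
has a finite filtration with subquotients $\Phi\otimes\bigwedge^j\mathfrak n\,[j]$.

Suppose $\Phi$ has a positive weight. Choose $d$ maximal such that $H^d(\Phi)$ has one, say $\mu$. Since $\mathfrak n$ has negative weights, the weight $\mu$ parts of the terms with $j\ge1$ lie in degrees $\le d-1$. So $H^d(\Phi)_\mu$ survives in $F^0|_B$, a contradiction.

Hence $\Phi$ has weights $\le0$. The terms with $j\ge1$ then have negative weights, so $\Phi$ and $F^0|_B$ have the same weight zero part.

**Step 2.** Let $\delta:V\to X$ be the diagonal, and put $L=R\operatorname{Hom}_{\mathcal O(V)}(\delta^*F,\mathcal O(V))$. By adjunction,
$$R\operatorname{Hom}(F,\theta_\lambda)=R\Gamma(B,L\otimes k_\lambda).$$
The ring $\mathcal O(V)=\operatorname{Sym}(\mathfrak g/\mathfrak n)$ has weights $\ge0$, and its weight zero part is $R$.

Represent $\delta^*F$, equivariantly for $T\times\mathbb G_m$, by a bounded above complex of finite free modules $\mathcal O(V)\otimes E^i$. The generators of weight $\le0$ span a subcomplex. The quotient reduces at $0$ to the positive weight part of $\Phi$, so it is acyclic by the graded Nakayama lemma. We may thus assume that all $E^i$ have weights $\le0$.

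It follows that $L$ has weights $\ge0$. Its weight zero part $L_0$ is the $R$-dual of a complex $R\otimes E_0^\bullet$ with reduction $\Phi_0$. Since $\Phi_0$ is bounded by Step 1, this complex is perfect.

**Step 3.** The cohomology of a $B$-module $M$ is computed by the weight zero part of the normalized Hochschild complex $M\otimes\mathcal O(N)_+^{\otimes\bullet}$. The augmentation ideal $\mathcal O(N)_+$ has positive weights. Therefore $R\Gamma(B,L\otimes k_\lambda)$ vanishes for $\lambda>0$, and equals $L_0$ for $\lambda=0$. ∎

Taking $F=\mathbf 1$ gives
$$\operatorname{Ext}^*(\mathbf 1,\mathbf 1)=R,\quad\text{in cohomological degree }0.\tag{4.2}$$

Let $\mathcal H\subset\mathcal C$ be the thick subcategory generated by the grading shifts of all products of the $\Delta_s$, $s\in S$, including the empty product. It is monoidal and contains each $\nabla_s$, by (2.2). Lemma 4.1 shows that all $a_w$ are $\le0$ on $\mathcal H$. For $F\in\mathcal H$ put
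$$\sigma(F)=\{w\in W:a_w(F)=0\}.$$

By Lemma 4.1 and (2.2), both $\sigma(F\Delta_s)$ and $\sigma(F\nabla_s)$ lie in $\sigma(F)\cup\sigma(F)s$. Apply the last assertion of Lemma 4.1 to $F$ and to $F\nabla_s$. For $w<ws$ this gives
$$\sigma(F)\subset\{w\}\Rightarrow\sigma(F\Delta_s)\subset\{ws\},\qquad\sigma(F)\subset\{ws\}\Rightarrow\sigma(F\nabla_s)\subset\{w\}.\tag{4.3}$$
Lemma 4.2 and the graded Nakayama lemma give
$$\operatorname{Ext}^*(F,\mathbf 1)=0\iff1\notin\sigma(F).\tag{4.4}$$

In particular, **$\sigma(F)=\varnothing$ implies $F=0$.** Indeed, for every product $b$ of the $\Delta_s$ we then have $\operatorname{Ext}^*(F,b)=\operatorname{Ext}^*(Fb^{-1},\mathbf 1)=0$. Hence $\operatorname{Ext}^*(F,F)=0$.

**Lemma 4.3.** *The $\nabla_s$, $s\in S$, satisfy the braid relations up to grading shift.*

*Proof.* For two reduced words $s_1\cdots s_n=s'_1\cdots s'_n$, put
$$K=\Delta_{s_1}\cdots\Delta_{s_n}\nabla_{s'_n}\cdots\nabla_{s'_1}.$$
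By (4.3), $\sigma(K)\subset\{1\}$. Let $M$ be the $R$-dual of the perfect complex $R\operatorname{Hom}(K,\mathbf 1)$. By (4.2), the canonical map $K\to M\otimes_R\mathbf 1$ induces an isomorphism on $\operatorname{Ext}^*(-,\mathbf 1)$. Its cone has empty $\sigma$ by (4.4), so it vanishes. Applying $\mathbb V$ and (3.1) gives $M\approx R$. Thus $K\approx\mathbf 1$. ∎

The extended affine braid group has the following presentation [BR1, §1.1]. Its generators are $T_s$ ($s\in S$) and $\theta_\lambda$ ($\lambda\in\Lambda$). Its relations are the finite braid relations, $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
$$T_s\theta_\lambda=\theta_\lambda T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad\theta_\lambda=T_s\theta_{s\lambda}T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1.$$
For dominant $\lambda$ one has $T_{t_\lambda}=\theta_\lambda$.

By Lemmas 2.1 and 4.3, this group maps to the group of invertible objects of $\mathcal C$ modulo $\approx$, with $T_s\mapsto\nabla_s$. For $x\in W_e$ let $\nabla_x$ be the image of $T_x$, and put $\Delta_x=\nabla_{x^{-1}}^{-1}$. By (3.1), $\mathbb V\nabla_x\approx R_x$.

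For $s\in S_a\setminus S$ we can write $T_s=bT_tb^{-1}$ with $t\in S$ and $b$ in the braid group. Indeed, either $\Omega$ moves $s$ into $S$, or (in types $E_8,F_4,G_2$) $st$ has order 3 for some $t\in S$. Put $\mathcal B_s=b\,\mathcal B_t\,b^{-1}$. Then (2.2), Lemma 2.1(3) and $\mathbb V\mathcal B_s\cong\mathsf B_s$ hold for all $s\in S_a$.

**Proposition 4.4.** *For $x,y\in W_e$, the module $\operatorname{Ext}^*(\Delta_x,\nabla_y)$ vanishes if $x\ne y$. If $x=y$, it is $\approx R$, in cohomological degree $0$.*

*Proof.* First let $x=1$. The case $y=1$ is (4.2). For $y\in W\setminus\{1\}$, (4.3) and (4.4) give
$$\operatorname{Ext}^*(\mathbf 1,\nabla_y)=\operatorname{Ext}^*(\Delta_{y^{-1}},\mathbf 1)=0.$$
If $y\notin W$, then $y\in Wt_\lambda W$ for some dominant $\lambda\ne0$. So $\nabla_y\approx b\,\theta_\lambda b'$, with $b,b'$ in the image of the finite braid group. Since $b^{-1}b'^{-1}\in\mathcal H$, Lemma 4.2 gives
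$$\operatorname{Ext}^*(\mathbf 1,\nabla_y)\approx\operatorname{Ext}^*(b^{-1}b'^{-1},\theta_\lambda)=0.$$

The case $x\in\Omega$ follows by invertibility. We now induct on the length of $x$. If $xs<x$, then
$$\operatorname{Ext}^*(\Delta_x,\nabla_y)\approx\operatorname{Ext}^*(\Delta_{xs},\nabla_y\nabla_s)\approx\operatorname{Ext}^*(\Delta_{xs},\nabla_{ys}).$$
The second step is clear if $ys>y$. If $ys<y$, then $y\ne xs$, so $\operatorname{Ext}^*(\Delta_{xs},\nabla_y)=0$ by induction. The triangles (2.2) then allow us to replace $\nabla_y\nabla_s$ by $\nabla_y\Delta_s\approx\nabla_{ys}$. ∎

## 5. Proof of Theorem A

Let $\mathcal T\subset\mathcal C$ be generated by the $\mathcal B_s$ ($s\in S_a$) and $\nabla_\omega$ ($\omega\in\Omega$) under convolution, sums, summands and grading shifts. It is closed under duals.

**Proposition 5.1.** *We have $\operatorname{Ext}^i(\mathcal T,\mathcal T)=0$ for $i\ne0$, and $\mathbb V:\mathcal T\to\mathrm{SBim}$ is a monoidal equivalence.*

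*Proof.* The object $\nabla_y\mathcal B_s$ is an extension of grading shifts of $\nabla_y$ and $\nabla_{ys}$. To see this, use the first triangle in (2.2) if $ys>y$, and the second otherwise. The same holds with $\Delta$ in place of $\nabla$.

So every product of generators is an iterated extension of objects $\nabla_y(m)$, and also of objects $\Delta_y(m)$. Proposition 4.4 gives the vanishing.

A monoidal functor preserves duals. For full faithfulness it therefore suffices to show that
$$\operatorname{Hom}(\mathbf 1,F)\to\operatorname{Hom}_{\mathcal A}(R,\mathbb VF)$$
is bijective when $F$ is an iterated extension of objects $\nabla_y(m)$. For $F=\nabla_y(m)$, both sides vanish if $y\ne1$, and (4.2) applies if $y=1$. On such extensions the left side is exact, by Proposition 4.4, and the right side is left exact. The five lemma completes the induction.

Finally, $\mathbb V$ matches the generators, and both categories are Karoubian. ∎

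**Lemma 5.2.** *The objects $\theta_\lambda\nabla_w(m)$, for $\lambda\in\Lambda$, $w\in W$ and $m\in\mathbb Z$, generate $\mathcal C$ as a thick subcategory.*

*Proof.* Take a reduced word $w=s_1\cdots s_n$. Then $\nabla_w$ is the direct image of the structure sheaf of $Z_{s_1}\times_{\tilde{\mathfrak g}}\cdots\times_{\tilde{\mathfrak g}}Z_{s_n}$. It is therefore supported on $\bigcup_{y\le w}X_y$.

The Bott–Samelson map is an isomorphism over the Bruhat cell of $w$. Over $wB$, the equations of the $Z_{s_i}$ are
$$\xi(e_{\beta_i})=0,\qquad\beta_i=s_1\cdots s_{i-1}\alpha_i.$$
These are independent linear equations defining $V_w\subset V$. So $\nabla_w\approx\mathcal O_{X_w}$ away from the lower strata.

By dévissage along the strata, it remains to show that the line bundles $\mathcal O\otimes k_\lambda(m)$ generate $D^b\mathrm{Coh}^{B_w\times\mathbb G_m}(V_w)$. The ring $\mathcal O(V_w)$ is polynomial over $R$, on variables of positive weight. For an object $M$, the complex $M\otimes^L_{\mathcal O(V_w)}R$ has finitely many weights, and we induct on their number.

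If $M\ne0$, let $\mu$ be the lowest weight of its cohomology. The part of $M$ of weight $\le\mu$ is $B_w$-stable and quasi-isomorphic to $M_\mu$, which is a perfect complex over $R$. So $\mathcal O(V_w)\otimes^L_RM_\mu$ is built from the given line bundles. Passing to the cone of $\mathcal O(V_w)\otimes^L_RM_\mu\to M$ removes the weight $\mu$ from the restriction to $R$ and introduces no other. ∎

By Proposition 5.1, the mapping spectra between objects of $\mathcal T$ are discrete. Since $K^b$ is the stable envelope of an additive category, compatibly with monoidal structures [LMRSW, §3], the inclusion extends to a fully faithful exact monoidal functor
$$K^b(\mathrm{SBim})\cong K^b(\mathcal T)\to\mathcal C.$$
Its image is thick, because $\mathcal T$ is Karoubian. By (2.2) the image contains the whole image of the braid group. By Lemma 5.2 it is all of $\mathcal C$. This proves the first equivalence.

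Now let $k$ be a field. By §3, the map $\tilde{\mathfrak g}\to\mathfrak g^*$ is generically a $W$-cover, so elements of $R^W$ descend to rational functions on $\mathfrak g^*$. These functions are regular, by properness and normality. Thus $\mathrm{St}^\wedge$ is obtained by the flat base change that completes $R^W$.

Pullback to $\mathrm{St}^\wedge$ is monoidal, and it replaces $\operatorname{Ext}^i(F,F')$ by $\hat R\otimes_R\operatorname{Ext}^i(F,F')$. So the summands of pullbacks of objects of $\mathcal T$ form a copy of $\mathrm{SBim}^\wedge$ with no nonzero higher Ext groups. The proof of Lemma 5.2 uses $T$-weights and not the grading, so it applies over $\hat R$. The preceding argument now gives the second equivalence. ∎

## 6. Proof of Theorem B

From now on $p$ is very good, and $k=\mathbb O$ is the ring of Witt vectors of $\mathbb F$. Tilting modules lift to $\mathbb O$ [J, II.E].

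Let $W_e$ act on $R_\hbar=R[\hbar]$, where $\deg\hbar=2$, by $t_\lambda(h)=h-\hbar\langle\lambda,h\rangle$. This action is faithful, so generic decompositions are determined by the bimodule structure. Let $\mathrm{SBim}_\hbar$ be generated by the bimodules $R_\hbar\otimes_{R_\hbar^s}R_\hbar(1)$ and $(R_\hbar)_\omega$. Reduction modulo $\hbar$ sends these to the generators of $\mathrm{SBim}$.

### 6.1. Quoted results

**(F1) Soergel bimodules** ([A1, §§2–4], whose hypothesis holds here by [A2]). The category $\mathrm{SBim}_\hbar$ is Krull–Schmidt. Up to shift, its indecomposables are objects $\mathsf B(x)$, $x\in W_e$, whose generic support contains $x$ and lies in $\{y\le x\}$. The generators attached to $S_a$ are self-dual. For each object $M$, the *stalk* $\operatorname{st}M$, defined as the image of $M$ in $M^1$, is a free module.

Here is a consequence. We have $\operatorname{Hom}(M,R_\hbar)=(\operatorname{st}M)^*$, where Hom now includes all degrees. The generic decomposition of $M$ is defined as soon as the elements $h_\alpha+n\hbar$ are inverted. Consider a specialization to a domain in which these elements remain nonzero. The specialized free stalk surjects onto the new stalk and has the same rank, so the two are equal. By duality, **Hom modules between Soergel bimodules commute with such specializations.**

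**(F2) Good filtrations** ([J, II.4], [KLT]). Over $\mathbb F$, the module $\operatorname{Sym}\mathfrak g$ has a good filtration. For dominant $\lambda$, the complex $R\Gamma(T^*(G/B),\mathcal O(\lambda))$ lies in degree $0$ and has a good filtration.

Filtering $\operatorname{Sym}(\mathfrak g/\mathfrak n)$ gives the same statement for $R\Gamma(\tilde{\mathfrak g},\mathcal O(\lambda))$. Hence the tensor products of these modules with tilting modules are $G$-acyclic, over $\mathbb F$ and over $\mathbb O$. The same holds for the Rees algebra $U_\hbar$ of the enveloping algebra. In particular, for tilting $E$, the formation of $(E\otimes U_\hbar)^G$ commutes with reduction modulo $p$ and with setting $\hbar=0$ or $1$.

**(F3) The Kostant section** ([R, §§3–4]). The ring $R^W=(\operatorname{Sym}\mathfrak g)^G$ is polynomial, its formation commutes with reduction modulo $p$, and $R$ is free over it. The map $\Sigma\to\operatorname{Spec}R^W$ is a trivial $N^+$-torsor. We identify $\mathcal Z=U_\hbar^G$ with $R_\hbar^W$ by the Harish-Chandra isomorphism.

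For a representation $E$ that is finite free over $\mathbb O$, consider the Harish-Chandra bimodule $H=E\otimes U_\hbar$. Put $\mathfrak n_\psi=\{x-\psi(x):x\in\mathfrak n^+\}$, and define
$$\kappa(H)=(H/\mathfrak n_\psi H)^{N^+},\qquad K(E)=R_\hbar\otimes_{\mathcal Z}\kappa(H)\otimes_{\mathcal Z}R_\hbar,$$
graded as in §3.

**(F4) Characteristic zero** ([BF, Theorem 2 and its proof]). Over an algebraically closed field of characteristic zero, $\kappa$ is fully faithful on the bimodules $E\otimes U_\hbar$. Moreover, $\kappa(E\otimes U_\hbar)$ is the equivariant cohomology, with loop rotation, of the Satake sheaf of $E$.

Thus $K(E)$ is the equivariant cohomology of the pullback of that sheaf to the affine flag variety. By the decomposition theorem, it is a Soergel bimodule in characteristic zero.

### 6.2. Whittaker reduction over $\mathbb O$

By the PBW theorem, $H/\mathfrak n_\psi H$ is $\hbar$-flat and its grading is bounded below. Modulo $\hbar$ it is $E\otimes\mathcal O(\Sigma)$, which is $N^+$-acyclic by (F3). So $\kappa(H)$ is free over $\mathcal Z$ on each side, with reduction $(E\otimes\mathcal O(\Sigma))^{N^+}$. In particular,
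$$K(E)/\hbar=\mathbb V(E\otimes\mathcal O_{\mathrm{St}}).\tag{6.1}$$
The natural maps
$$\kappa(H)\otimes_{\mathcal Z}\kappa(H')\to\kappa(H\otimes_{U_\hbar}H'),\qquad\kappa(H)\otimes_{\mathcal Z}R_\hbar\to H/(\mathfrak n_\psi H+H\mathfrak n)\tag{6.2}$$
are maps of $\hbar$-flat modules and are isomorphisms modulo $\hbar$. So they are isomorphisms, and $\kappa$ is monoidal.

**Lemma 6.1.** *Let $R'$ be the localization of $R_\hbar$ at the prime $(p,\hbar)$. Then*
$$K(E)\otimes_{R_\hbar}R'\cong\bigoplus_{w\in W,\ \nu\in\Lambda}E_\nu\otimes R'_{wt_\nu}.$$
*Modulo $\hbar$, this gives the generic decomposition of (6.1).*

*Proof.* Let $\mathbb M=(U_\hbar/U_\hbar\mathfrak n)\otimes_{R_\hbar}R'$ be the universal Verma module. Projection to its lowest weight space induces a $B$-equivariant map $\mathbb M\to\mathcal O(N)\otimes R'$.

Modulo $\hbar$, this is pullback along the action map $N\times\mathfrak t^*\to V$. That map is an isomorphism where the $h_\alpha$ are invertible, as they are in $R'$. By Nakayama's lemma on each weight space, $\mathbb M\cong\mathcal O(N)\otimes R'$.

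Hence $(E\otimes\mathbb M)^N\cong E\otimes R'$. Invariant vectors of weight $\nu$ define maps to $E\otimes\mathbb M$ from the twist $\mathbb M_\nu$ of $\mathbb M$ by $t_\nu$. The resulting map
$$\bigoplus_\nu E_\nu\otimes\mathbb M_\nu\to E\otimes\mathbb M$$
reduces modulo $\hbar$ to the trivialization along $N$-orbits used in §3. So it is an isomorphism on each weight space.

Now take $\mathfrak n_\psi$-coinvariants, and use (6.2) and $R_\hbar\otimes_{\mathcal Z}R'=\bigoplus_wR'_w$. ∎

### 6.3. Tilting modules give Soergel bimodules

**Lemma 6.2.** *If $E$ is tilting, then $E\otimes\mathcal O_{\mathrm{St}}\in\mathcal T$.*

*Proof.* We have
$$\operatorname{Ext}^*(E\otimes\mathcal O_{\mathrm{St}},F)=H^*(G,E^*\otimes R\Gamma(\mathrm{St},F)).$$
The scheme $Z_s$ is symmetric in the two flags, so $\mathcal O_{Z_s}$ has direct image $\mathcal O_{\tilde{\mathfrak g}}$ under both projections. Hence $R\Gamma(\mathrm{St},F)$ is unchanged, up to grading shift, by finite braid elements acting on either side. For $F=\nabla_y$ it is therefore $R\Gamma(\tilde{\mathfrak g},\mathcal O(\lambda))$ with $\lambda$ dominant. By (F2),
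$$\operatorname{Ext}^{>0}(E\otimes\mathcal O_{\mathrm{St}},\mathcal T)=0.$$

The relative dualizing sheaf of $\tilde{\mathfrak g}\to\mathfrak g^*$ is $\approx\mathcal O$. As in Lemma 2.1(3), the dual of $E\otimes\mathcal O_{\mathrm{St}}$ is $\approx E^*\otimes\mathcal O_{\mathrm{St}}$. Since $E^*$ is tilting, we also get $\operatorname{Ext}^{>0}(\mathcal T,E\otimes\mathcal O_{\mathrm{St}})=0$.

By Theorem A, $E\otimes\mathcal O_{\mathrm{St}}$ is a bounded complex in $\mathcal T$. The two vanishing statements allow us to cancel, successively, its extreme terms in negative and positive degrees. ∎

**Proposition 6.3.** *If $E$ is tilting, then $K(E)\in\mathrm{SBim}_\hbar$.*

*Proof.* Write $K=K(E)$. By Lemma 6.2 and (6.1), $K/\hbar\in\mathrm{SBim}$. For $M\in\mathrm{SBim}_\hbar$ put
$$L=\operatorname{st}(K\otimes M),\qquad L_0=\operatorname{st}((K\otimes M)/\hbar).$$
The $R$-module $L_0$ is free by (F1). By Lemma 6.1, $L$ and $L_0$ have the same rank, and there is a surjection $L/\hbar\to L_0$.

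The module $L$ is free at $(p,\hbar)$ by Lemma 6.1. It is free at all primes not containing $p$ by (F4). So it is free at $(\mathfrak p,\hbar)$ for every prime $\mathfrak p\subset R$ of height $\le1$. At these primes, $L/\hbar$, $L^{**}/\hbar$ and $L_0$ agree.

The module $L^{**}/\hbar$ embeds in $\operatorname{Hom}(L^*,R)$, so it is torsion-free. It is therefore contained in $\bigcap_{\mathfrak p}(L_0)_{\mathfrak p}=L_0$. Since $L\to L_0$ is surjective, $L^{**}/\hbar=L_0$. By the graded Nakayama lemma, $L=L^{**}$ is free, with reduction $L_0$.

By duality, it follows that
$$\operatorname{Hom}(K,M)/\hbar=\operatorname{Hom}_{\mathcal A}(K/\hbar,M/\hbar)\quad\text{for all }M\in\mathrm{SBim}_\hbar.$$

Choose $M$ such that $K/\hbar$ is a summand of $M/\hbar$. The degree zero endomorphisms of $M$ form a finite $\mathbb O$-algebra, which surjects onto those of $M/\hbar$ by (F1). So the relevant idempotent lifts, and we may assume $K/\hbar\cong M/\hbar$. This isomorphism lifts to a map $K\to M$, which is an isomorphism by Nakayama's lemma. ∎

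Let $\mathrm{Sph}$ be the category of graded $\mathcal Z$-bimodules that are summands of restrictions of objects of $\mathrm{SBim}_\hbar$.

**Proposition 6.4.** *The functor $\kappa$ is a monoidal equivalence from the category of sums of shifts of $E\otimes U_\hbar$, with $E$ tilting, onto $\mathrm{Sph}$.*

*Proof.* Since $R_\hbar$ is free over $\mathcal Z$, Proposition 6.3 shows that $\kappa$ takes values in $\mathrm{Sph}$.

The map on Hom modules is a map of $p$-torsion-free modules, and by (F4) it is bijective after inverting $p$. To prove it bijective, it suffices to show that $\kappa$ is faithful over $\mathbb F$. A nonzero morphism over $\mathbb F$ is $\hbar^n\phi$, where $\phi$ is nonzero modulo $\hbar$. Since $G\cdot\Sigma$ is dense in $\mathfrak g^*$, the reduction of $\phi$ is nonzero on $\Sigma$. So $\hbar^n\kappa(\phi)\ne0$.

In particular, $\kappa(E(\lambda)\otimes U_\hbar)$ is indecomposable, where $E(\lambda)$ is the indecomposable tilting module of highest weight $\lambda$.

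Now let $M\in\mathrm{Sph}$ be indecomposable. The bimodule $R_\hbar\otimes_{\mathcal Z}R_\hbar=K(\mathbb O)$ is Soergel, hence so is
$$\tilde M=R_\hbar\otimes_{\mathcal Z}M\otimes_{\mathcal Z}R_\hbar.$$
Its generic support is a union of double cosets of $W$. An element $x$ of maximal length in this support is therefore the longest element of some $Wt_\lambda W$, with $\lambda$ dominant.

By (F1) and Lemma 6.1, both $\tilde M$ and $K(E(\lambda))$ contain a shift of $\mathsf B(x)$ as a summand. Restrict to $\mathcal Z$ on both sides. The Krull–Schmidt theorem gives $M\approx\kappa(E(\lambda)\otimes U_\hbar)$. ∎

### 6.4. Blocks

Let $A$ be the completion of $R_\hbar/(\hbar-1)$ at the maximal ideal $(p,\mathfrak t)$. The stabilizer of this ideal in $W_e$ is $W_p=p\Lambda\rtimes W$. This group has fundamental alcove $p\mathfrak a$; write $\Omega_p$ for its length zero subgroup.

Dilation identifies $W_e$ with $W_p$. Under this identification, $A$ is the completed specialization of $R_\hbar$ at $\hbar=p$. Let $\mathrm{SBim}_A$ be the Karoubian category obtained from $\mathrm{SBim}_\hbar$ by that specialization. It is generated by the $A\otimes_{A^r}A$, for reflections $r$ in the walls of $p\mathfrak a$, and by the $A_\omega$, for $\omega\in\Omega_p$. By (F1), reducing its Hom modules modulo $p$ gives $\mathrm{SBim}^\wedge$ over $\mathbb F$.

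Put $\Xi=\{y\in W_e:y\mathfrak a\subset p\mathfrak a\}$. For $M\in\mathrm{SBim}_\hbar$ and $y,z\in\Xi$, let $M_{y,z}$ be the completion of $M/(\hbar-1)$ at the pair of points $(y^{-1}(0),z^{-1}(0))$ modulo $p$. We regard it as an $A$-bimodule by means of $y$ and $z$.

**Lemma 6.5.** *For fixed $y,z\in\Xi$, the summands of the bimodules $M_{y,z}$ are exactly the objects of $\mathrm{SBim}_A$.*

*Proof.* The map $u\mapsto u^{-1}(0)$ identifies $\Omega_p\backslash\Xi=W_p\backslash W_e$ with $\Lambda/p\Lambda$. Hence
$$(M\otimes M')_{y,z}=\bigoplus_{u\in\Omega_p\backslash\Xi}M_{y,u}\otimes_AM'_{u,z}.\tag{6.3}$$
Completion retains exactly the generic components $x$ with $yxz^{-1}\in W_p$. For the generators $M$ this gives three cases.

- Let $M=(R_\hbar)_\omega$ with $\omega\in\Omega$. Then $M_{y,z}$ is $0$ or $A_{\omega'}$ with $\omega'\in\Omega_p$, and $M_{y,y\omega}=A$.
- Let $M$ be the generator attached to $s$, and suppose $ysy^{-1}\notin W_p$. Then $ys\in\Xi$. Again $M_{y,z}$ is $0$ or some $A_{\omega'}$, and $M_{y,ys}=A$.
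- Let $M$ be the generator attached to $s$, and suppose $r=ysy^{-1}\in W_p$. No root lies in $p\Lambda$, so $r$ is the reflection in a wall of $p\mathfrak a$. Then $M_{y,z}$ is $0$ or $A\otimes_{A^r}A_{\omega'}$, and $M_{y,y}=A\otimes_{A^r}A$.

By (6.3), every $M_{y,z}$ lies in $\mathrm{SBim}_A$.

Conversely, any two alcoves inside $p\mathfrak a$ are joined by a gallery inside $p\mathfrak a$. The first two cases thus show that, for any $y,z$, the bimodule $A$ is a summand of some $M_{y,z}$.

Every wall of $p\mathfrak a$ is a wall of an alcove inside it, and $A_{\omega'}=(R_\hbar)_{\omega'y,y}$. So every generator of $\mathrm{SBim}_A$ occurs for some pair of indices. By (6.3), every product of generators occurs as a summand for every pair. ∎

Given $a,b$, put $I=I(a)$ and $J=I(b)$. Choose $y,z\in\Xi$ with $y(0)=a$ and $z(0)=b$. Then $y^{-1}(0)\in W(-a)$.

The completion of $\mathcal Z/(\hbar-1)$ at this point modulo $p$ is the ring of invariants in $A$ of the group
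$$yWy^{-1}\cap W_p=\operatorname{Stab}_{W_p}(a).$$
Since $p$ does not divide the index of the root lattice in $\Lambda$, this stabilizer lies in the non-extended dilated affine Weyl group. It is therefore $W_I$, and the completion is $A^I$. By (F3), $A^I/p=\hat R^I$. The same statements hold for $b$ and $J$.

Restrict $M\in\mathrm{SBim}_\hbar$ to $\mathcal Z$ on both sides, set $\hbar=1$, and complete at the two central characters. The result is a direct sum of restrictions of bimodules $M_{y',z'}$ with $y'(0)=a$ and $z'(0)=b$, one of which is $M_{y,z}$. By Lemma 6.5, the summands of completions of objects of $\mathrm{Sph}$ are exactly the summands of restrictions of objects of $\mathrm{SBim}_A$ to $(A^I,A^J)$.

Setting $\hbar=1$ is exact on graded modules, and completion is flat. So both operations commute with the Hom modules in Proposition 6.4. It remains to reduce modulo $p$. Idempotents lift along this reduction, since all endomorphism algebras are finite over complete local rings.

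On the Harish-Chandra side, (F2) shows that the reduction is $\text{HC-tilt}(a,b)$. On the Soergel side,
$$\operatorname{Hom}_{A^I\text{-}A^J}(M,M')=\operatorname{Hom}_{A\text{-}A}(A\otimes_{A^I}M\otimes_{A^J}A,\ M').$$
The first argument on the right lies in $\mathrm{SBim}_A$, because $A\otimes_{A^I}A=K(\mathbb O)_{y,y}$, and similarly for $J$. By (F1), the reduction of the right side is
$$\operatorname{Hom}_{\mathrm{SBim}^\wedge}\big(\hat R\otimes_{\hat R^I}(M/p)\otimes_{\hat R^J}\hat R,\ M'/p\big).$$
This is the Hom module in $\mathrm{SBim}^\wedge_{I,J}$. Indeed, the extension of an $(\hat R^I,\hat R^J)$-linear map is $W_I\times W_J$-equivariant, so it preserves generic decompositions exactly when its composite with the multiplication map to $M'/p$ does.

We have proved
$$\text{HC-tilt}(a,b)\cong\mathrm{SBim}^\wedge_{I,J}.$$
These equivalences respect tensor products because $\kappa$ does.

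### 6.5. Derived categories

We now work over $\mathbb F$. By (F2), the bimodules $E\otimes U^b$, with $E$ tilting, have no higher extensions among themselves. So the functor
$$K^b(\text{HC-tilt}(a,b))\to D^b\,\mathrm{HC}(a,b)$$
is fully faithful. It respects tensor products, because these bimodules are projective on each side.

It remains to show that every finitely generated equivariant $U^b$-module $M$ lies in the thick subcategory generated by the $E\otimes U^b$.

Let $\hat{\mathcal Z}$ be the completion of $U^G$ used to define $U^b$. We use the following theorem from [vdK]. Let a reductive group over a noetherian ring act on a finitely generated commutative algebra $C$. Then each cohomology group of a finitely generated equivariant $C$-module is finite over $C^G$.

Take $C=\mathcal Z_p\otimes_{\mathcal Z_p^G}\hat{\mathcal Z}$, where $\mathcal Z_p$ is the $p$-centre. Then $U^b$ is finite over $C$, and $C^G=\hat{\mathcal Z}$. So each $\operatorname{Ext}^i(E\otimes U^b,M)$ is finite over $\hat{\mathcal Z}$, for every finite-dimensional representation $E$.

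Suppose first that $M$ is killed by the maximal ideal of $\hat{\mathcal Z}$. Then $M$ is finitely generated over $U$. Apply the induction of Lemma 5.2 to the Rees module of a $G$-stable good filtration, using the degree in place of the weight. This shows that $M$ is built from finitely many modules $E\otimes U$. Every $E$ is built from tilting modules, so this case follows by completion.

For general $M$, let $\mathrm{Kos}$ be the Koszul complex on a regular system of parameters of $\hat{\mathcal Z}$. By the previous case, $M\otimes\mathrm{Kos}$ lies in the thick subcategory $\langle\mathsf T\rangle$ generated by a single $\mathsf T=E\otimes U^b$ with $E$ tilting. Put
$$\mathsf E=\operatorname{End}\mathsf T,\qquad H=R\operatorname{Hom}(\mathsf T,M).$$
Then $\mathsf E$ is finite over $\hat{\mathcal Z}$, and $H\otimes\mathrm{Kos}$ is perfect over $\mathsf E$. By Nakayama's lemma, $H$ has bounded cohomology. Its derived reduction modulo the radical of $\mathsf E$ is a summand of that of $H\otimes\mathrm{Kos}$, so it is bounded too. Hence $H$ is perfect.

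Let $M'$ be the cone of the evaluation map $H\otimes^L_{\mathsf E}\mathsf T\to M$. The object $M'\otimes\mathrm{Kos}$ lies in $\langle\mathsf T\rangle$ and is right orthogonal to $\mathsf T$, so it vanishes. By Nakayama's lemma, $\operatorname{Ext}^*(E'\otimes U^b,M')=0$ for every representation $E'$. Thus $M'=0$, and $M\in\langle\mathsf T\rangle$. This completes the proof of Theorem B. ∎

## References

- [A1] N. Abe, *A bimodule description of the Hecke category*, Compos. Math. 157 (2021); arXiv:1901.02336.
- [A2] N. Abe, *A homomorphism between Bott–Samelson bimodules*, Nagoya Math. J. (2024).
- [A3] N. Abe, *Singular Soergel bimodules for realizations*.
- [B] R. Bezrukavnikov, *On two geometric realizations of an affine Hecke algebra*, Publ. Math. IHÉS 123 (2016).
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008); arXiv:0707.3799.
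- [BR1] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. ÉNS 45 (2012); arXiv:1101.3702.
- [BR2] R. Bezrukavnikov, S. Riche, *Hecke action on the principal block of a semisimple algebraic group*, Compos. Math. 158 (2022); arXiv:2009.10587.
- [BR3] R. Bezrukavnikov, S. Riche, *On two modular geometric realizations of an affine Hecke algebra*, arXiv:2402.08281.
- [BY] R. Bezrukavnikov, Z. Yun, *On Koszul duality for Kac–Moody groups*, Represent. Theory 17 (2013).
- [D] C. Dodd, *Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras*, arXiv:1108.4028.
- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [J] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.
- [KLT] S. Kumar, N. Lauritzen, J. F. Thomsen, *Frobenius splitting of cotangent bundles of flag varieties*, Invent. Math. 136 (1999).
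- [L] I. Losev, *On modular Soergel bimodules, Harish-Chandra bimodules, and category O*, arXiv:2302.05782.
- [LMRSW] Y. L. Liu, A. Mazel-Gee, D. Reutter, C. Stroppel, P. Wedrich, *A braided monoidal $(\infty,2)$-category of Soergel bimodules*, arXiv:2401.02956.
- [LY] G. Lusztig, Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020).
- [MR] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018).
- [Q] *Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category*, arXiv:2606.26331.
- [R] S. Riche, *Kostant section, universal centralizer, and a modular derived Satake equivalence*, Math. Z. 286 (2017); arXiv:1411.3112.
- [vdK] W. van der Kallen, *Good Grosshans filtration in a family*, arXiv:1109.5822.
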